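\documentclass[12pt,a4paper]{article}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ob}[thm]{Observation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\hl}[1]{\textbf{\textit{#1}}}
\newcommand{\bulletline}{\par\medskip\centerline{$\bullet\bullet\bullet$}\medskip\noindent}
\newcommand{\AB}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Bnorm}[1]{\Bigl\lVert#1\Bigr\rVert}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
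\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{The Index of $E_0$-Semigroups on II$_1$ Factors:\\
Invariance and Quantization\thanks{AMS 2020 subject classification 46L55, 46L37, 46L53, 46L08}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Powers' boundary representation of 1988 assigns to each $E_0$-semigroup on a II$_1$ factor a number, the \emph{Powers--Alevras index}. We prove that this number is invariant under cocycle conjugacy, which was an open problem.

We then determine its range. In analogy with Jones' theorem on subfactors, the possible values are exactly $2\cos(\pi/m)$ for $m=2,3,4,\ldots$ and the points of $[2,\infty]$. All of them occur on the hyperfinite II$_1$ factor. The discrete series is realized by Brownian motions with braid statistics on time ordered Fock modules.

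A finite index is the dimension of a bimodule, which is itself a cocycle conjugacy invariant. As an application, we classify the free flows by their rank.
\end{abstract}

\section{Introduction}

Let $M$ be a II$_1$ factor with separable predual and trace $\tr$. An \hl{$E_0$-semigroup} on $M$ is a pointwise $\sigma$-weakly continuous semigroup $\alpha=(\alpha_t)_{t\in\R_+}$ of normal unital endomorphisms. Each $\alpha_t$ preserves the trace, so it extends to an isometry $S_t$ of $L^2(M)$, and
\begin{equation}\label{*}\tag{$*$}
S_t(x\xi)~=~\alpha_t(x)S_t\xi.
\end{equation}
Let $\delta$ and $-G$ be the generators of $\alpha$ and $S$. The quotient $\dom(G^*)/\dom(G)$ is a Hilbert space with inner product $\AB{G^*\xi,\eta}+\AB{\xi,G^*\eta}$. In the paper that started the theory of $E_0$-semigroups, Powers \cite{Pow88} showed that $[\xi]\mapsto[x\xi]$ defines on it a $*$-representation of $\dom(\delta)$, the \hl{boundary representation}. It has a largest subrepresentation that extends to a normal representation of $M$. Following Alevras \cite{Ale04}, the \hl{index} $\ind(\alpha)\in[0,\infty]$ is the Murray--von Neumann dimension of this $M$-module.

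One wishes to classify $E_0$-semigroups up to \hl{cocycle conjugacy}. This is the relation generated by isomorphisms and by perturbations $\beta_t=\Ad(u_t)\circ\alpha_t$, where $u$ is a strongly continuous family of unitaries in $M$ with $u_{s+t}=u_s\alpha_s(u_t)$. On type I factors, the analogous index is an invariant because it coincides with that of Arveson \cite{Arv89}; see Powers and Price \cite{PoPr90}. On II$_1$ factors, invariance has remained open. The problem is recorded in the introductions of Margetts and Srinivasan \cite{MaSr13,MaSr14}, who had to get around it in order to show that Clifford flows of different ranks are not cocycle conjugate. Our first result solves it.

\begin{thm}\label{invthm}
The index of $\alpha$ is determined by the chain of subfactors $(\alpha_s(M))_{0\le s\le t}$ of $M$, for any $t>0$. In particular, cocycle conjugate $E_0$-semigroups on II$_1$ factors have the same index.
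\end{thm}

\bulletline
Arveson's index is the dimension of a Hilbert space. The values of $\ind$ computed in \cite{Ale04} are also integers or infinite; the Clifford flow of rank $n\in\{1,2,\ldots,\infty\}$, for instance, has index $n$. We know of no other value in the literature. On the other hand, the dimension of an $M$-module can be any positive real number. Our main result shows what actually happens.

\begin{thm}\label{mainthm}
For $d\in[0,\infty]$ the following conditions are equivalent:
\begin{enumerate}
\item\label{1} $d$ is the index of an $E_0$-semigroup on some II$_1$ factor.
\item\label{2} $d\in\{2\cos(\pi/m)\colon m=2,3,4,\ldots\}\cup[2,\infty]$.
\item\label{3} $d$ is the index of an $E_0$-semigroup on the hyperfinite II$_1$ factor $\cR$.
\end{enumerate}
\end{thm}

The nonzero values are the square roots of the indices of subfactors. Indeed, we obtain \ref{1} $\Rightarrow$ \ref{2} from the theorem of Jones \cite{Jon83}, by finding a subfactor of index $d^2$ inside the boundary representation. Right multiplication gives a second boundary representation on the same space. On the subspace $\cI_\alpha$ where both are normal we get a Hilbert $M$-bimodule, which we call the \hl{index correspondence}.

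\begin{thm}\label{corrthm}
Let $\alpha$ be an $E_0$-semigroup on a II$_1$ factor $M$.
\begin{enumerate}
\item\label{c1} If $\beta$ is a cocycle perturbation of $\alpha$, then $\cI_\alpha\cong\cI_\beta$ as $M$-bimodules.
\item\label{c2} If $\ind(\alpha)<\infty$, then the left and the right dimension of $\cI_\alpha$ both equal $\ind(\alpha)$.
\end{enumerate}
\end{thm}

The correspondence remains useful when the index is infinite. The free flows on $L(\mathbb{F}_\infty)$ have trivial gauge group and trivial super product system, whatever their rank \cite{MaSr13}. Their index correspondences do distinguish them.

\begin{cor}\label{freecor}
Two free flows are cocycle conjugate if and only if they have the same rank.
\end{cor}

\begin{rem}
These notes start from two matters left open by Skeide and Sumesh \cite{SkSu14}. Equation \eqref{*} is the left linearity that characterizes their CP-H-extendable maps, but for an algebra smaller than that of all adjointable operators. This is the situation at the end of \cite[Section 5]{SkSu14}. Moreover, $\alpha$ itself is a minimal CP-H-extendable semigroup on the Hilbert module $M$. For such semigroups, the question set aside in \cite[Section 4]{SkSu14}, when two of them have isomorphic product systems, is the classification of $\alpha$ up to cocycles. Skeide's index for product systems \cite{Ske06} does not help here, since it requires a central unit, and a nonzero $v\in M$ with $\alpha_t(x)v=vx$ for all $x$ exists only if $\alpha_t$ is inner. One may regard $\cI_\alpha$ as its substitute.
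\end{rem}

\bulletline
Theorem \ref{invthm} is proved in Section \ref{invSEC}. We identify the index as a noncommutative version of the martingale multiplicity of a filtration in the sense of Davis and Varaiya \cite{DaVa74}. Section \ref{corrSEC} proves Theorem \ref{corrthm} and \ref{1} $\Rightarrow$ \ref{2} of Theorem \ref{mainthm}. Since \ref{3} $\Rightarrow$ \ref{1} is trivial, it remains to construct examples on $\cR$. The trivial semigroup has index $0$, and Clifford flows give $1$ and $\infty$. The interval $[2,\infty)$ and Corollary \ref{freecor} are treated in Section \ref{contSEC}.

Section \ref{discSEC} constructs the values $2\cos(\pi/m)$ for $m\ge4$. It combines the Fock spaces with generalized statistics of Liguori and Mintchev \cite{LiMi95} and of Bo\.zejko and Speicher \cite{BoSp94} with operator-valued fields as in Shlyakhtenko \cite{Shl99}. That left and right fields commute in the presence of a braid relation and a crossing relation is a known mechanism; see Correa da Silva and Lechner \cite{CoLe23} and, for correspondences, Kumar and Wirth \cite{KuWi24}. We include the argument in the form we need. The new points are the computation of the index and the proof that the algebra is a hyperfinite factor.

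\section{Proof of Theorem \ref{invthm}}\label{invSEC}

\subsection*{The boundary representation as a boundary value}

Put $M_t:=\alpha_t(M)$. Then $e_t:=S_tS_t^*$ is the projection onto $L^2(M_t)$. Let $e_\infty$ be the limit of this decreasing family. By Cooper's theorem \cite{Coo47}, we may identify
\begin{equation}\label{cooper}
(\U-e_\infty)L^2(M)~=~L^2(\R_+,D)
\end{equation}
for a Hilbert space $D$, in such a way that $S_t$ becomes the right shift. Any such identification will do. For $\xi\in L^2(M)$ we denote by $s\mapsto\xi(s)$ the function corresponding to $(\U-e_\infty)\xi$. For $s<r$, the projection $e_s-e_r$ is multiplication by the indicator function $1_{[s,r]}$.

Let $M_c$ be the $C^*$-algebra of all $x\in M$ with $\norm{\alpha_t(x)-x}\to0$ as $t\to0$. It is the norm closure of $\dom(\delta)$. It is invariant under $\alpha$, and it is $\sigma$-weakly dense in $M$.

\begin{lem}\label{Pilem}
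There is a unique normal unital homomorphism $\Pi\colon M\to L^\infty(\R_+,\cB(D))$ such that, for all $x$, $\xi$, and $r$,
\begin{equation}\label{Pidef}
(\alpha_r(x)\xi)(s)~=~\Pi(x)(r-s)\,\xi(s)\qquad\text{for almost all }s\in[0,r].
\end{equation}
For $x\in M_c$ the function $\Pi(x)$ has a norm continuous version. If we put $\pi(x):=\Pi(x)(0)$, then $\Pi(x)(v)=\pi(\alpha_v(x))$, and the restriction of $\pi$ to $\dom(\delta)$ is the boundary representation.
\end{lem}

\begin{proof}
The operator $\alpha_r(x)$ commutes with $e_s$ for $s\le r$. So it is reduced by $L^2([0,r],D)$ and is decomposable there. Thus, for fixed $r$, Equation \eqref{Pidef} defines a normal unital homomorphism into $L^\infty([0,r],\cB(D))$. Since $\alpha_{r+t}(x)S_t=S_t\alpha_r(x)$, these definitions are consistent for different $r$. The semigroup law gives $\Pi(\alpha_t(x))=\Pi(x)(\bullet+t)$. Hence, for $x\in M_c$, the function $\Pi(x)$ is the $L^\infty$-limit of its averages $\frac1t\int_0^t\Pi(x)(\bullet+v)\,dv$, which are norm continuous. This proves all but the last statement.

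For $\xi\in\dom(G^*)$ the function $\xi(\bullet)$ lies in the first Sobolev space, and $[\xi]\mapsto\xi(0)$ is a unitary from $\dom(G^*)/\dom(G)$ onto $D$. Let $x\in\dom(\delta)$. By the Cauchy--Schwarz inequality, the averages of $(x\xi)(\bullet)$ and of $(\alpha_r(x)\xi)(\bullet)$ over $[0,r]$ differ by at most
\[
r^{-1/2}\norm{\alpha_r(x)-x}\,\norm{\xi}~\le~r^{1/2}\norm{\delta(x)}\,\norm{\xi}.
\]
Letting $r\to0$ and using \eqref{Pidef}, we get $(x\xi)(0)=\pi(x)\xi(0)$.
\end{proof}

The conjugation $J\colon x\mapsto x^*$ of $L^2(M)$ commutes with all $S_t$ and $S_t^*$. So, on \eqref{cooper}, it acts pointwise by a conjugation $j$ of $D$. Therefore right multiplication by $\alpha_r(x)$ is described as in \eqref{Pidef} by $\Pi'(x):=j\Pi(x^*)j$. For $x\in M_c$ we put $\pi'(x):=j\pi(x^*)j$. The ranges of $\Pi$ and $\Pi'$ commute. By continuity, so do those of $\pi$ and $\pi'$.

\begin{defi}
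Let $D_\ell$ be the set of all $\eta\in D$ for which the functional $\AB{\eta,\pi(\bullet)\eta}$ on $M_c$ extends to a normal functional on $M$. Let $D_r=jD_\ell$ be the corresponding set for $\pi'$. We put $\cI_\alpha:=D_\ell\cap D_r$.
\end{defi}

The algebra $M$ is a direct summand of $M_c^{**}$, and $D_\ell$ is the range of the corresponding central projection in $\pi(M_c)''$. So $D_\ell$ is a closed subspace invariant under $\pi$ and $\pi'$, and it carries the largest subrepresentation of $\pi$ that extends normally to $M$. That is,
\[
\ind(\alpha)~=~\dim_MD_\ell.
\]
Applying $j$, we see that this is also the dimension of the right $M$-module $D_r$.

\begin{ob}\label{compob}
Suppose $\rho$ is a normal representation of $M$ on $D$ such that
\[
(\alpha_r(x)\xi)(s)~=~\rho(\alpha_{r-s}(x))\,\xi(s)\qquad\text{for almost all }s\in[0,r],
\]
for all $r$, all $\xi$, and all $x$ in a generating subset of $M$. By normality, $\Pi(x)$ is the function $v\mapsto\rho(\alpha_v(x))$ for every $x\in M$. So $\pi$ is the restriction of $\rho$, and $D_\ell=D$. The same holds on the right. This is how we shall compute all our examples.
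\end{ob}

\subsection*{A formula for the index}

We first recall how to read off the dimension of a module from its bounded vectors.

\begin{lem}\label{dimlem}
Let $K$ be a separable normal left $M$-module. Then $\dim_MK$ is the supremum of $\sum_i\norm{\eta_i}^2$ over all finite families $\eta_1,\ldots,\eta_n\in K$ such that
\begin{equation}\label{bdd}
\Bnorm{\sum_iy_i\eta_i}^2~\le~\sum_i\norm{y_i}_2^2\qquad(y_i\in M).
\end{equation}
\end{lem}

\begin{proof}
Such a family defines a contractive module map $T\colon L^2(M)^n\to K$. For the canonical trace on the commutant of $M$ we have $\sum_i\norm{\eta_i}^2=\Tr(T^*T)=\Tr(TT^*)\le\dim_MK$. Conversely, $K\cong\bigoplus_iL^2(M)p_i$ with projections $p_i$ such that $\sum_i\tr(p_i)=\dim_MK$, and any finitely many of the vectors $p_i$ fulfill \eqref{bdd}.
\end{proof}

\begin{prop}\label{formprop}
For each $t>0$, the number $t\cdot\ind(\alpha)$ is the supremum of $\sum_i\norm{\xi_i}^2$ over all finite families $\xi_1,\ldots,\xi_n\in(\U-e_t)L^2(M)$ such that
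\begin{equation}\label{adm}
\Bnorm{\sum_ix_i(e_s-e_r)\xi_i}^2~\le~(r-s)\sum_i\norm{x_i}_2^2
\qquad(0\le s<r\le t,~x_i\in M_r).
\end{equation}
\end{prop}

\begin{proof}
For $x_i=\alpha_r(y_i)$ with $y_i\in M_c$, Lemma \ref{Pilem} turns \eqref{adm} into
\begin{equation}\label{adm'}
\frac1{r-s}\int_s^r\Bnorm{\sum_i\pi(\alpha_{r-v}(y_i))\xi_i(v)}^2dv~\le~\sum_i\norm{y_i}_2^2.
\end{equation}
By Kaplansky's density theorem, it suffices to check \eqref{adm} for such $x_i$. If $\eta_1,\ldots,\eta_n\in D_\ell$ fulfill \eqref{bdd}, then the functions $\xi_i:=1_{[0,t]}\eta_i$ fulfill \eqref{adm'}. So the supremum is at least $t\cdot\ind(\alpha)$.

Conversely, suppose the $\xi_i$ fulfill \eqref{adm}. For almost every $s\in[0,t)$ we have
\[
\lim_{r\downarrow s}\frac1{r-s}\int_s^r\norm{\xi_i(v)-\xi_i(s)}^2\,dv~=~0\qquad(i=1,\ldots,n).
\]
Fix such an $s$; the choice does not involve the $y_i$. Letting $r\downarrow s$ in \eqref{adm'}, we obtain
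\[
\Bnorm{\sum_i\pi(y_i)\xi_i(s)}^2~\le~\sum_i\norm{y_i}_2^2\qquad\text{for all }y_i\in M_c.
\]
In particular, the functional defined by $\xi_i(s)$ on $M_c$ is dominated by $\tr$, so $\xi_i(s)\in D_\ell$. By density, the vectors $\xi_i(s)$ fulfill \eqref{bdd}. Hence $\sum_i\norm{\xi_i(s)}^2\le\ind(\alpha)$. Integration over $s$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{invthm}]
The supremum in Proposition \ref{formprop} refers only to $M$ and to the subfactors $M_s$ with $s\le t$. Now let $\beta_s=\Ad(u_s)\circ\alpha_s$ for a cocycle $u$. For $s\le t$ we have $u_s^*u_t=\alpha_s(u_{t-s})\in M_s$, and therefore
\[
\beta_s(M)~=~u_sM_su_s^*~=~u_tM_su_t^*.
\]
So the single automorphism $\Ad(u_t)$ maps the chain of $\alpha$ over $[0,t]$ onto that of $\beta$.
\end{proof}

\section{The index correspondence: Restrictions on the index}\label{corrSEC}

\begin{proof}[Proof of Theorem \ref{corrthm}(\ref{c1})]
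We use the $2\times2$ matrix trick of Connes \cite{Con73}. Let $u$ be the cocycle, and consider on $M_2(\C)\otimes M$ the $E_0$-semigroup
\[
\gamma_t~:=~\Ad\begin{pmatrix}\U&0\\0&u_t\end{pmatrix}\circ(\id\otimes\alpha_t).
\]
Denote the matrix units by $p_{ab}$. The projections $p_{11}$ and $p_{22}$ are fixed by $\gamma$, and on the two diagonal corners $\gamma$ is $\alpha$ and $\beta$, respectively. So the subspaces $p_{aa}L^2(M_2(\C)\otimes M)p_{aa}$ reduce the isometries of $\gamma$. If $D,\pi,\pi'$ are the boundary data of $\gamma$, then by \eqref{Pidef} those of $\alpha$ and of $\beta$ are the spaces $\pi(p_{aa})\pi'(p_{aa})D$ with the actions of the respective corner. A vector in such a space takes the same value on $x$ as on $p_{aa}xp_{aa}$. So its functionals are normal on the corner if and only if they are normal on the whole algebra. We conclude that
\[
\cI_\alpha~=~p_{11}\cI_\gamma p_{11},\qquad\cI_\beta~=~p_{22}\cI_\gamma p_{22}.
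\]
The element $p_{21}$ need not be norm continuous under $\gamma$, but on $\cI_\gamma$ all of $M_2(\C)\otimes M$ acts from both sides. Thus $\eta\mapsto p_{21}\eta p_{12}$ is a bilinear unitary from $\cI_\alpha$ onto $\cI_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corrthm}(\ref{c2})]
It suffices to show $D_\ell=D_r$, and we may assume $D_\ell\ne\{0\}$. Since $\dim_MD_\ell$ is finite, the commutant of $M$ on $D_\ell$ is a II$_1$ factor. It contains the restrictions of all $\pi'(x)$. Extend its trace to a normal state $\psi$ of $\cB(D)$ supported on $D_\ell$. For $v>0$,
\[
\psi_v(x)~:=~\frac1v\int_0^v\psi\bigl(\Pi'(x)(s)\bigr)\,ds
\]
defines a normal state of $M$. For $x\in M_c$ the integrand is $\psi(\pi'(\alpha_s(x)))$. So $\psi_v$ is tracial on $M_c$, hence on $M$. As $M$ is a factor, $\psi_v=\tr$. Letting $v\to0$, we find $\psi\circ\pi'=\tr$ on $M_c$.

A trace preserving anti-homomorphism from $M_c$ into a II$_1$ factor is isometric for $\norm{\bullet}_2$, and therefore extends normally to $M$. This shows $D_\ell\subset D_r$. Applying $j$, we get the opposite inclusion.
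\end{proof}

Recall Jones' theorem \cite{Jon83}: The index of an inclusion of II$_1$ factors lies in the set $\{4\cos^2(\pi/m)\colon m\ge3\}\cup[4,\infty]$, and each of these values is the index of an inclusion of hyperfinite factors.

\begin{proof}[Proof of \ref{1} $\Rightarrow$ \ref{2} in Theorem \ref{mainthm}]
Let $0<d=\ind(\alpha)<\infty$. Let $P$ be the commutant of the right action of $M$ on $\cI_\alpha$. By Theorem \ref{corrthm}(\ref{c2}), $P$ is a II$_1$ factor with $\dim_P\cI_\alpha=1/d$. It contains the left action of $M$, and
\[
[P:M]~=~\frac{\dim_M\cI_\alpha}{\dim_P\cI_\alpha}~=~d^2.\qedhere
\]
\end{proof}

\section{The continuous series and the free flows}\label{contSEC}

On a Fock space, one finds the identification \eqref{cooper} by splitting off the particle with the smallest time. For a function $f$ on $\R_+$ we write $f_t$ for its right shift by $t$.

\subsection*{The values in $[2,\infty)$}

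Let $\cF$ be the antisymmetric Fock space over $L^2(\R_+,\C^2)$, with vacuum $\Omega$ and creators $\ell(\bullet)$. Let $v_+,v_-$ be the standard basis of $\C^2$, to which we give the charges $+1$ and $-1$. Let $\cF^{(k)}$ be the subspace of total charge $k$. Fix $\mu\in(0,1)$. The operators
\[
b(f)~:=~\sqrt\mu\,\ell(fv_+)+\sqrt{1-\mu}\,\ell(\bar fv_-)^*\qquad(f\in L^2(\R_+))
\]
raise the charge by one. They form the representation of the canonical anticommutation relations due to Araki and Wyss \cite{ArWy64}. The vacuum is cyclic and separating for the von Neumann algebra they generate. With the vacuum state, this algebra is the infinite tensor power of $M_2(\C)$ for the state with eigenvalues $\mu$ and $1-\mu$. The gauge action $b(f)\mapsto e^{i\theta}b(f)$ is a tensor power of conjugations with diagonal matrices.

Let $M$ be the fixed point algebra of the gauge action. It is well known that $M\cong\cR$. (It is generated by the fixed points in the finite tensor powers, and on these the vacuum state is a trace. It is a factor, because it contains the finite permutations of the tensor factors, and only the scalars commute with all of these.) We have $L^2(M)=\cF^{(0)}$, and $b(f)\mapsto b(f_t)$ defines an $E_0$-semigroup $\alpha^\mu$ on $M$.

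\begin{prop}\label{contprop}
$\displaystyle\ind(\alpha^\mu)=\frac{\mu}{1-\mu}+\frac{1-\mu}{\mu}$. So every $d\in[2,\infty)$ is an index on $\cR$.
\end{prop}

\begin{proof}
For an $n$-particle function $F$ with $n\ge1$, put
\begin{equation}\label{Wdef}
(WF)(s)(t_2,\ldots,t_n)~:=~\sqrt n\,F(s,s+t_2,\ldots,s+t_n).
\end{equation}
By antisymmetry, $F$ is determined by its restriction to the region where the first variable is the smallest, and this region carries the fraction $1/n$ of $\norm{F}^2$. So $W$ is a unitary from $\cF\ominus\C\Omega$ onto $L^2(\R_+,\C^2\otimes\cF)$, and it intertwines the shifts. Restricting to charge zero, we obtain \eqref{cooper} with
\[
D~=~(v_+\otimes\cF^{(-1)})\oplus(v_-\otimes\cF^{(1)}).
\]
If $s<r$, then $g_r(s)=0$, so $\ell(g_r)$ cannot create the first particle in \eqref{Wdef}. We get $(W\ell(g_r)F)(s)=-(\id\otimes\ell(g_{r-s}))(WF)(s)$. Since $\ell(g_r)$ commutes with the projection onto the Fock space over $[r,\infty)$, the same relation holds for the adjoints. Gauge invariant polynomials in the $b(f)$ and $b(f)^*$ are even, so for them the signs cancel. By Observation \ref{compob}, the index is $d_{-1}+d_1$, where $d_k:=\dim_M\cF^{(k)}$.

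For $\norm f=1$, the operator $w:=b(f)$ is a partial isometry with $p:=w^*w\in M$, $ww^*=\U-p$, and $\tr(p)=\mu$. It maps $p\cF^{(k)}$ unitarily onto $(\U-p)\cF^{(k+1)}$, and it conjugates $pMp$ onto $(\U-p)M(\U-p)$. Since $\dim_{pMp}pK=\dim_MK/\tr(p)$ for every module $K$, we get $d_k/\mu=d_{k+1}/(1-\mu)$. Together with $d_0=1$, this gives the formula.
\end{proof}

\subsection*{Proof of Corollary \ref{freecor}}

Let $n\in\{1,2,\ldots,\infty\}$, and now let $\cF$ be the full Fock space over $L^2(\R_+,\C^n)$. The operators $\ell(f)+\ell(f)^*$ with $f$ real generate a II$_1$ factor $M$ with $L^2(M)=\cF$. Right multiplication by these operators is given by the same expression in the right creators. The \hl{free flow of rank $n$} is the $E_0$-semigroup $\alpha$ induced by $f\mapsto f_t$; see \cite{Ale04,MaSr13}.

Almost every tuple of times has a unique smallest entry $s$. Cut the tuple there, and subtract $s$ from the entries on either side. This gives \eqref{cooper} with $D=\cF\otimes\C^n\otimes\cF$. For $s<r$, a left creator or annihilator with argument $f_r$ acts on the left factor $\cF$, with argument $f_{r-s}$. The right ones act on the right factor. By Observation \ref{compob},
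\[
\cI_\alpha~=~L^2(M)\otimes\C^n\otimes L^2(M).
\]
This is a module of dimension $n$ over $M\mathbin{\bar\otimes}M^{op}$. That dimension is unchanged under isomorphisms and, by Theorem \ref{corrthm}(\ref{c1}), under cocycle perturbations.\qed

\section{The discrete series: Brownian motion with braid statistics}\label{discSEC}

Throughout this section, $d=2\cos(\pi/m)$ with $m\ge4$. The following theorem completes the proof of Theorem \ref{mainthm}.

\begin{thm}\label{discthm}
There is an $E_0$-semigroup on $\cR$ with index $d$.
\end{thm}

\subsection*{The one-particle correspondence}

Choose hyperfinite II$_1$ factors $Q\subset P$ with $[P:Q]=d^2$. Let $\E\colon P\to Q$ be the trace preserving conditional expectation, and let $p\in P$ be a projection of trace $1/d$. Put
\[
N~:=~pPp\oplus Q,\qquad\tr(a\oplus b)~:=~\tfrac12\bigl(d\tr_P(a)+\tr_P(b)\bigr).
\]
We turn $X:=pP\oplus Pp$ into a correspondence over $N$ by
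\[
(a\oplus b)(y\oplus z)(a'\oplus b'):=ayb'\oplus bza',\qquad
\AB{y\oplus z,y'\oplus z'}_N:=z^*z'\oplus d\,\E(y^*y').
\]
The involution $\overline{y\oplus z}:=z^*\oplus y^*$ satisfies
\begin{equation}\label{conj}
\overline{a\xi b}~=~b^*\bar\xi a^*,\qquad
\tr\AB{\bar\xi,\bar\eta}_N~=~\tr\AB{\eta,\xi}_N\qquad(a,b\in N).
\end{equation}
By Pimsner and Popa \cite{PiPo86}, there are finitely many $y_i\in P$ with $\sum_iy_i\E(y_i^*\bullet)=\id_P$ and $\sum_iy_iy_i^*=d^2\U$. Choose also finitely many $z_i\in Pp$ with $\sum_iz_iz_i^*=\U$. The elements $d^{-1/2}py_i\oplus0$ and $0\oplus z_i$ together form a finite family $(\xi_i)$ in $X$ such that
\begin{equation}\label{frame}
\sum_i\xi_i\AB{\xi_i,\xi}_N~=~\xi,\qquad\sum_i\AB{\bar\xi_i,\bar\xi_i}_N~=~d\U.
\end{equation}

We write $\odot$ for the tensor product of correspondences over $N$, and put $c:=\sum_i\xi_i\odot\bar\xi_i$. By \eqref{conj} and \eqref{frame}, the map $c^*:=\AB{c,\bullet}_N$ is given by
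\begin{equation}\label{cap}
c^*(\xi\odot\eta)~=~\AB{\bar\xi,\eta}_N.
\end{equation}
So $c^*$ is bilinear, that is, $c$ commutes with $N$. Moreover, $c^*c=d\U$ and $(\id\odot c^*)(c\odot\id)=\id$. Taking adjoints, $(c^*\odot\id)(\id\odot c)=\id$. These are the Temperley--Lieb relations.

Let $q:=ie^{i\pi/2m}$, so that $q^2+q^{-2}=-d$. Following Kauffman \cite{Kau87}, define on $X\odot X$ the bilinear operator
\[
\sigma~:=~q\id+q^{-1}cc^*.
\]
We write $\sigma_k$ and $c_k^*$ for $\sigma$ and $c^*$ acting on the factors $k$ and $k+1$ of a tensor power. By expanding and using the Temperley--Lieb relations, one sees that $\sigma$ is unitary and fulfills the \hl{braid relation} and the \hl{crossing relation}
\begin{equation}\label{braid}
\sigma_1\sigma_2\sigma_1~=~\sigma_2\sigma_1\sigma_2,\qquad
c_1^*\sigma_2^{\pm1}~=~c_2^*\sigma_1^{\mp1}.
\end{equation}
(Both sides of the latter equal $q^{\pm1}c_1^*+q^{\mp1}c_2^*$.) The spectrum of $\sigma$ is contained in $\{q,\omega\}$, where $\omega:=-q^{-3}$, and $\sigma c=\omega c$. Since $m\ge4$,
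\begin{equation}\label{nonsym}
q^2~=~-e^{i\pi/m}~\ne~1,\qquad\omega^2~=~-e^{-3i\pi/m}~\ne~1.
\end{equation}

\subsection*{The Fock space and the fields}

This subsection uses only \eqref{conj}, \eqref{cap}, \eqref{braid}, and the fact that $\sigma$ is a bilinear unitary. Later we shall apply it to a second correspondence.

Let $H_n$ be the Hilbert space completion of $X^{\odot n}$ for $\tr\AB{\bullet,\bullet}_N$, so that $H_0=L^2(N)$. Put $K_n:=L^2(\R_+^n,H_n)$. On $K_n$ we define bilinear unitaries
\[
(T_kF)(t_1,\ldots,t_n)~:=~\sigma_k^{\sgn(t_{k+1}-t_k)}F(\ldots,t_{k+1},t_k,\ldots)\qquad(1\le k<n).
\]
Clearly $T_k^2=\id$, and $T_k$ commutes with $T_l$ if $|k-l|\ge2$. The relation $T_1T_2T_1=T_2T_1T_2$ amounts to
\[
\sigma_1^{\ve_{12}}\sigma_2^{\ve_{13}}\sigma_1^{\ve_{23}}~=~\sigma_2^{\ve_{23}}\sigma_1^{\ve_{13}}\sigma_2^{\ve_{12}},\qquad\ve_{kl}:=\sgn(t_l-t_k).
\]
This follows from the braid relation, because $\ve_{13}$ equals $\ve_{12}$ or $\ve_{23}$. So the $T_k$ generate a unitary representation of the symmetric group $\mathfrak S_n$. Let $P_n$ be the projection onto the space $\cF_n$ of invariant vectors. We put
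\[
\cF~:=~\bigoplus_{n\ge0}\cF_n,\qquad\Omega~:=~\U\in\cF_0.
\]
Restricting functions to ordered tuples identifies $\cF$ with the Hilbert space completion of a time ordered Fock module in the sense of Bhat and Skeide \cite{BhSk00}.

A \hl{test function} is a compactly supported step function $f\colon\R_+\to X$. It is \hl{real} if $\bar f=f$. Define maps $K_n\to K_{n+1}$ by
\[
(L_fF)(t,\bt)~:=~f(t)\odot F(\bt),\qquad(L'_fF)(\bt,t)~:=~F(\bt)\odot f(t).
\]
From \eqref{conj} we get
\begin{equation}\label{rip}
\tr\AB{x\odot\eta,y\odot\zeta}_N~=~\tr\bigl(\AB{x,y}_N\AB{\bar\zeta,\bar\eta}_N\bigr)\qquad(x,y\in X^{\odot n},~\eta,\zeta\in X).
\end{equation}
So $L'_f$, like $L_f$, is bounded uniformly in $n$. On $K_n$ the adjoints are
\[
L_{\bar f}^*F=\int c_1^*\bigl(f(t)\odot F(t,\bullet)\bigr)\,dt,\qquad
L_{\bar f}'^*F=\int c_n^*\bigl(F(\bullet,t)\odot f(t)\bigr)\,dt.
\]
The left and right \hl{creators} are defined on $\cF_n$ by
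\begin{equation}\label{crea}
\begin{split}
\ell(f)&~:=~\sqrt{n+1}\,P_{n+1}L_f~=~\frac1{\sqrt{n+1}}\sum_{k=1}^{n+1}T_{k-1}\cdots T_1L_f,\\
\ell'(f)&~:=~\sqrt{n+1}\,P_{n+1}L'_f~=~\frac1{\sqrt{n+1}}\sum_{k=1}^{n+1}T_k\cdots T_nL'_f.
\end{split}
\end{equation}
In the $k$th summand of either sum, $f$ is evaluated at the $k$th variable. The adjoints of the creators are $\sqrt nL_f^*$ and $\sqrt nL_f'^*$ on $\cF_n$. On the algebraic direct sum of the $\cF_n$ we define the \hl{fields}
\[
\phi(f)~:=~\ell(f)+\ell(\bar f)^*,\qquad\phi'(f)~:=~\ell'(f)+\ell'(\bar f)^*.
\]
They are linear in $f$. The left fields $\phi(f)$ commute with the right action of $N$, and the right fields $\phi'(f)$ with the left action.

\begin{lem}\label{commlem}
$\phi(f)$ and $\phi'(g)$ commute for all test functions $f$ and $g$.
\end{lem}

\begin{proof}
On $\cF_n$, both products of $\ell(f)$ and $\ell'(g)$ equal $\sqrt{(n+1)(n+2)}\,P_{n+2}L_fL'_g$. So left and right creators commute, and so do their adjoints. It remains to show that $[\ell(\bar f)^*,\ell'(g)]=[\ell'(\bar g)^*,\ell(f)]$. In each of these commutators all summands of \eqref{crea} but one cancel. On $\cF_n$ we are left with $L_{\bar f}^*T_1\cdots T_nL'_g$ and $L_{\bar g}'^*T_n\cdots T_1L_f$, respectively. Put $\ve_k:=\sgn(t_k-t)$. Applied to $F$ and evaluated at $\bt$, these two operators give
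\[
\int c_1^*\sigma_2^{\ve_1}\cdots\sigma_{n+1}^{\ve_n}\bigl(f(t)\odot F(\bt)\odot g(t)\bigr)\,dt
\]
and
\[
\int c_{n+1}^*\sigma_n^{-\ve_n}\cdots\sigma_1^{-\ve_1}\bigl(f(t)\odot F(\bt)\odot g(t)\bigr)\,dt.
\]
By the crossing relation, $c_1^*\sigma_2^{\ve_1}\sigma_3^{\ve_2}\cdots\sigma_{n+1}^{\ve_n}=c_2^*\sigma_3^{\ve_2}\cdots\sigma_{n+1}^{\ve_n}\sigma_1^{-\ve_1}$. After $n$ such steps, the first integrand has become the second.
\end{proof}

The norm of a field on $\cF_n$ is $O(\sqrt{n+1})$. So all finite particle vectors are entire analytic vectors, and the fields of real test functions are essentially self-adjoint. For the same reason, the double exponential series of two fields converges absolutely on these vectors. Hence, for real $f$ and $g$, the unitaries $e^{i\phi(f)}$ and $e^{i\phi'(g)}$ commute.

\begin{defi}
$M$ is the von Neumann algebra on $\cF$ generated by the left action of $N$ and by the $e^{i\phi(f)}$ for all real test functions $f$.
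\end{defi}

\begin{lem}\label{tracelem}
$\Omega$ is a cyclic and separating trace vector for $M$. Under the resulting identification $L^2(M)=\cF$, right multiplication by $e^{i\phi(f)}$ is $e^{i\phi'(f)}$.
\end{lem}

\begin{proof}
The closure of $M\Omega$ reduces the fields. So it contains $\cF_0$ and all $\phi(f_1)\cdots\phi(f_n)\Omega$. The top components of these vectors are total in $\cF_n$. By induction on $n$, the vector $\Omega$ is cyclic. In the same way it is cyclic for the algebra generated by the right action of $N$ and the $e^{i\phi'(f)}$. That algebra lies in $M'$, so $\Omega$ is separating.

We have $\phi(f)\Omega=f=\phi'(f)\Omega$. By Lemma \ref{commlem}, it follows that $e^{i\phi(f)}\Omega=e^{i\phi'(f)}\Omega$. Also $a\Omega=\Omega a$ for $a\in N$. Thus $M$ is generated by unitaries $u$ such that $u\Omega=u'\Omega$ for a unitary $u'\in M'$. Every such $u$ lies in the centralizer of the vacuum state, which is therefore a trace, and $u'$ is right multiplication by $u$.
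\end{proof}

The fields are affiliated with $M$ and have finite moments. So polynomials in the fields lie in $L^s(M)$ for all $s<\infty$. As usual, we identify $x\in L^2(M)$ with $x\Omega\in\cF$.

\begin{ob}\label{functob}
Let $\kappa(t)=at+b$ with $a>0$ and $b\ge0$. Put $f^\kappa:=a^{-1/2}f\circ\kappa^{-1}$, extended by zero. The same substitution in all variables defines an isometry $V$ of $\cF$, because $\kappa$ does not change the signs in $T_k$. This isometry fixes $\Omega$, commutes with $N$, and fulfills $V\phi(f)=\phi(f^\kappa)V$. So the trace of every word in the generators of $M$ is unchanged under $f\mapsto f^\kappa$. Consequently, there is a normal trace preserving endomorphism of $M$ that fixes $N$, sends $\phi(f)$ to $\phi(f^\kappa)$, and extends to $V$.

For $\kappa(s)=s+t$ we call this endomorphism $\alpha_t$. Its extension $S_t$ is the shift in all variables, which is strongly continuous. So $\alpha$ is an $E_0$-semigroup on $M$.
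\end{ob}

\subsection*{$M$ is a factor and the index is $d$}

\begin{prop}\label{facprop}
$M$ is a II$_1$ factor.
\end{prop}

\begin{proof}
Let $z$ be in the center of $M$, and let $Z_n\in\cF_n$ be the components of $z\Omega$. For real $f$ and $\lambda\in\R$ we have $e^{i\lambda\phi(f)}z\Omega=e^{i\lambda\phi'(f)}z\Omega$. Pairing with $\cF_{n+1}$ and differentiating at $\lambda=0$, we get
\[
(\ell(f)-\ell'(f))Z_n~=~(\ell'(\bar f)^*-\ell(\bar f)^*)Z_{n+2}.
\]
By linearity this holds for all test functions. Replace $f$ by $\rho_\nu f$, where $\rho_\nu(t):=(-1)^{\lfloor2^\nu t\rfloor}$, and let $\nu\to\infty$. The right-hand side tends to zero by the Riemann--Lebesgue lemma. By \eqref{crea}, the left-hand side has the form $(n+1)^{-1/2}\sum_{k=1}^{n+1}\rho_\nu(t_k)Y_k$, with $Y_k\in K_{n+1}$ independent of $\nu$. For $k\ne l$, the functions $\rho_\nu(t_k)\rho_\nu(t_l)$ tend to zero in the weak$^*$ topology. So the summands are asymptotically orthogonal, and every $Y_k$ vanishes.

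Now $Y_{n+1}=T_n\cdots T_1L_fZ_n-L'_fZ_n$. So, for each $\xi\in X$ and almost all $(\bt,t)$,
\begin{equation}\label{central}
\sigma_n^{\sgn(t-t_n)}\cdots\sigma_1^{\sgn(t-t_1)}\bigl(\xi\odot Z_n(\bt)\bigr)~=~Z_n(\bt)\odot\xi.
\end{equation}
Let $n\ge1$. Comparing a value of $t$ slightly above $t_n$ with one slightly below, we see that $\sigma_n^2$ fixes $Z_n(\bt)\odot\xi$. By \eqref{nonsym}, this vector is zero. By \eqref{rip} and \eqref{frame}, $\sum_i\norm{Z_n(\bt)\odot\xi_i}^2=d\norm{Z_n(\bt)}^2$. Hence $Z_n=0$.

So $z$ lies in the center $\C\oplus\C$ of $N$. For $n=0$, Equation \eqref{central} reads $\xi z=z\xi$, which forces the two scalars to be equal. Thus $M$ is a finite factor. It is infinite-dimensional because it contains $N$.
\end{proof}

\begin{prop}\label{indprop}
$\ind(\alpha)=d$.
\end{prop}

\begin{proof}
Formula \eqref{Wdef} defines a unitary $W$ from $\cF\ominus\cF_0$ onto $L^2(\R_+,X\odot\cF)$, for the same reason as there, and $W$ intertwines the shifts. So we have \eqref{cooper} with $D=X\odot L^2(M)$. Extend $W$ by zero on $\cF_0$.

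Let $s<r$. If we evaluate $\ell'(g_r)F$ at a tuple with first entry $s$, the summand $k=1$ in \eqref{crea} vanishes, because $g_r(s)=0$. The other summands do not involve $T_1$. Therefore
\[
(W\ell'(g_r)F)(s)~=~(\id\odot\ell'(g_{r-s}))(WF)(s).
\]
The operator $\ell'(g_r)$ commutes with the projection $e_r$ onto the functions supported in the sets $[r,\infty)^n$. So the same relation holds for the adjoints, hence for the right fields and their exponentials. Also, $W$ commutes with the right action of $N$. By Observation \ref{compob}, $D_r=X\odot L^2(M)$ with its natural right action of $M$. By \eqref{frame}, this module is isomorphic to the range of the projection matrix $(\AB{\xi_i,\xi_k}_N)_{i,k}$ on a direct sum of copies of $L^2(M)$. Its dimension is
\[
\sum_i\tr\AB{\xi_i,\xi_i}_N~=~\sum_i\tr\AB{\bar\xi_i,\bar\xi_i}_N~=~d.\qedhere
\]
\end{proof}

\subsection*{$M$ is hyperfinite}

We follow the idea of Connes \cite{Con76} that an approximately inner flip forces injectivity. We embed two copies of $M$ into a larger algebra, and rotate one onto the other by inner automorphisms. Each step will rotate by an angle of order $\ve$ and lose only $o(\ve)$.

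Let $\wt X:=\C^2\otimes X$, with componentwise involution, and let $\wt\sigma:=\mathrm{flip}\otimes\sigma$. We call the standard basis vectors $v_1,v_2$ of $\C^2$ \hl{colors}. Relations \eqref{conj}, \eqref{cap}, and \eqref{braid} hold for $\wt X$, $\wt\sigma$, and $\wt c:=\sum_av_a\otimes v_a\otimes c$. So we obtain a Fock space $\wt\cF$ and a finite von Neumann algebra $\wt M$ with $L^2(\wt M)=\wt\cF$. By the argument of Observation \ref{functob}, there are trace preserving embeddings $\iota_1,\iota_2\colon M\to\wt M$ that fix $N$ and fulfill $\iota_a(\phi(f))=\phi(v_a\otimes f)$.

\begin{lem}\label{coarselem}
Let $M$ act on $L^2(\wt M)$ from the left by $\iota_2$ and from the right by $\iota_1$. This bimodule is isomorphic to the relative tensor product $L^2(M)\otimes_NL^2(M)$.
\end{lem}

\begin{proof}
The space $\cF_k\otimes_N\cF_n$ consists of the vectors in $K_k\otimes_NK_n=K_{k+n}$ that are invariant under $\mathfrak S_k\times\mathfrak S_n$. Send such a vector $F$ to
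\[
UF~:=~\binom{k+n}k^{1/2}\wt P_{k+n}\bigl(v_2^{\otimes k}\otimes v_1^{\otimes n}\otimes F\bigr).
\]
Different cosets of $\mathfrak S_k\times\mathfrak S_n$ produce different color patterns, hence orthogonal vectors. So $U$ is isometric. It is onto, because an invariant vector is determined by those components in which color $2$ precedes color $1$. By the first equalities in \eqref{crea}, $U$ turns $\ell(f)\otimes\id$ into $\ell(v_2\otimes f)$ and $\id\otimes\ell'(f)$ into $\ell'(v_1\otimes f)$. Since $U$ preserves the particle number and is $N$-bilinear, it is $M$-bilinear.
\end{proof}

\begin{lem}\label{fliplem}
There is a net of unitaries $u_\lambda\in\wt M$ such that $\norm{u_\lambda\iota_1(x)u_\lambda^*-\iota_2(x)}_2\to0$ for all $x\in M$.
\end{lem}

\begin{proof}
(i) \emph{A local generator.} For a bounded interval $I$ and $\xi\in X$, put $\phi_a^I(\xi):=\phi(|I|^{-1/2}1_I\,v_a\otimes\xi)$. Consider the skew-adjoint affiliated operator
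\[
h_I~:=~\sum_i\bigl(\phi_1^I(\xi_i)\phi_2^I(\bar\xi_i)-\phi_2^I(\xi_i)\phi_1^I(\bar\xi_i)\bigr).
\]
As the colors are orthogonal, $h_I\Omega$ is a two-particle vector. With $\Delta:=v_1\otimes v_2-v_2\otimes v_1$, and using $\sigma c=\omega c$, we find
\begin{equation}\label{hvec}
(h_I\Omega)(t_1,t_2)~=~\frac{1_{I\times I}(t_1,t_2)}{\sqrt2\,|I|}\bigl(1-\omega^{\sgn(t_2-t_1)}\bigr)\,\Delta\otimes c.
\end{equation}
Since $c$ commutes with $N$, so does $h_I$.

We claim that $h_I$ also commutes with $\phi(f)$ whenever $f$ vanishes on $I$. For such $f$, the annihilators vanish on $h_I\Omega$. So $\phi(f)h_I\Omega=\ell(f)h_I\Omega$, while $h_I\phi(f)\Omega=\phi'(f)h_I\Omega=\ell'(f)h_I\Omega$. The adjoint of the crossing relation gives $\sigma_2^\ve\sigma_1^\ve(\xi\odot c)=c\odot\xi$ for $\ve=\pm1$. If $t\notin I$ and $t_1,t_2\in I$, then $t-t_1$ and $t-t_2$ have the same sign. Therefore $T_2T_1L_fh_I\Omega=L'_fh_I\Omega$. Applying $\wt P_3$ proves the claim.

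An element that commutes with $h_I$ in the algebra of affiliated operators commutes with the resolvents of $h_I$, hence with its bounded Borel functions. So the unitaries $e^{\ve h_I}$ $(\ve\in\R)$ commute with $N$ and with all fields supported outside $I$. They lie in the von Neumann algebra generated by $N$ and the fields supported in $I$. The $L^2$-space of that algebra is the Fock space over $I$.

\medskip
(ii) \emph{One interval.} Let $V_I\colon\wt H_1\to\wt\cF_1$ be the isometry $\zeta\mapsto|I|^{-1/2}1_I\zeta$. Regarding inner automorphisms as unitaries on $L^2(\wt M)$, we put
\[
A_\ve~:=~V_I^*\Ad(e^{\ve h_I})V_I.
\]
By Observation \ref{functob}, $A_\ve$ does not depend on $I$. So we take $I=[0,1]$ and drop it from the notation. The operator $A_\ve$ is $N$-bilinear. The algebra of bilinear operators on $\wt H_1$ is finite-dimensional, because $Q'\cap P$ is.

We have $(e^{\ve h}-\U)/\ve\to h$ in $L^4(\wt M)$. By H\"older's inequality, the matrix elements of $A_\ve$ are differentiable at $0$. By finite dimension, $A_\ve=\id+\ve B+o(\ve)$ in norm, where
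\[
\AB{v_b\otimes\eta,B(v_a\otimes\xi)}~=~\tr\bigl(h\,\phi_a(\xi)\phi_b(\bar\eta)\bigr)-\tr\bigl(h\,\phi_b(\bar\eta)\phi_a(\xi)\bigr).
\]
Put $\Delta_{ab}:=\AB{\Delta,v_a\otimes v_b}$ and $\gamma:=1-\operatorname{Re}\omega$. By \eqref{nonsym}, $\gamma>0$. From \eqref{hvec} and \eqref{cap} we get
\[
\tr\bigl(h\,\phi_a(\xi)\phi_b(\zeta)\bigr)
~=~-\bigl\langle h\Omega,\sqrt2\,1_{I\times I}\,v_a\otimes v_b\otimes(\xi\odot\zeta)\bigr\rangle
~=~-\gamma\Delta_{ab}\tr\AB{\bar\xi,\zeta}_N.
\]
By \eqref{conj}, the matrix element of $B$ is therefore $-2\gamma\Delta_{ab}\tr\AB{\eta,\xi}_N$. That is,
\[
B(v_1\otimes\xi)~=~-2\gamma\,v_2\otimes\xi,\qquad B(v_2\otimes\xi)~=~2\gamma\,v_1\otimes\xi.
\]
With $\theta:=-\pi/(4\gamma)$, we conclude that
\begin{equation}\label{rot}
(A_{\theta/n})^n~\longrightarrow~e^{\theta B},\qquad e^{\theta B}(v_1\otimes\xi)~=~v_2\otimes\xi.
\end{equation}

\medskip
(iii) \emph{Many intervals.} Let $\cG$ be the weak operator closure of the set of all $\Ad(u)$, where $u\in\wt M$ is a unitary commuting with $N$. It is compact. Since multiplication is separately continuous, it is a semigroup. We claim that, for each $\ve$, some element of $\cG$ acts on $\wt\cF_1=L^2(\R_+)\otimes\wt H_1$ as $\id\otimes A_\ve$.

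Let $w_n$ be the product of the commuting unitaries $e^{\ve h_I}$, where $I$ runs over the dyadic intervals of length $2^{-n}$ in $[0,n]$. Let $f\in\wt\cF_1$ be a test function with dyadic steps. For large $n$, part (i) shows that
\[
\Ad(w_n)f~=~\sum_I\Ad(e^{\ve h_I})(1_If),
\]
where the summand for $I$ lies in the Fock space over $I$. We look at the components of this vector.
\begin{itemize}
\item The component in $\wt\cF_0$ is zero, because $\Ad(w_n)$ fixes $\wt\cF_0$ pointwise.
\item For $k\ge2$, the component in $\wt\cF_k$ is supported in $\bigcup_II^k$, hence within distance $2^{-n}$ of the diagonal in each coordinate. Being bounded, it tends weakly to zero.
\item For every test function $g$ with dyadic steps and all large $n$, the definition of $A_\ve$ gives $\AB{g,\Ad(w_n)f}=\AB{g,(\id\otimes A_\ve)f}$.
\end{itemize}
So $\Ad(w_n)f\to(\id\otimes A_\ve)f$ weakly. Any cluster point of the $\Ad(w_n)$ proves the claim.

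\medskip
(iv) \emph{Conclusion.} Consider the operators $A$ on $\wt H_1$ for which $\id\otimes A$ is the restriction of an element of $\cG$. They form a closed semigroup. By (iii) and \eqref{rot}, it contains $e^{\theta B}$. So there is a net of unitaries $u_\lambda$, commuting with $N$, such that
\[
u_\lambda\phi(v_1\otimes f)u_\lambda^*~\longrightarrow~\phi(v_2\otimes f)
\]
weakly in $L^2(\wt M)$ for every test function $f$. All these vectors have the norm of their limit, so the convergence is in norm. For self-adjoint $a,b\in L^2(\wt M)$ one has $\norm{e^{ia}-e^{ib}}_2\le\norm{a-b}_2$. Thus the assertion of the lemma holds for $x=e^{i\phi(f)}$, and it holds for $x\in N$. The set of $x\in M$ for which it holds is a $*$-subalgebra that is closed in $M$ for $\norm{\bullet}_2$. So it is all of $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{discthm}]
By Propositions \ref{facprop} and \ref{indprop}, it remains to show that $M\cong\cR$. By Lemma \ref{coarselem}, the unitaries of Lemma \ref{fliplem} give unit vectors $\eta_\lambda\in L^2(M)\otimes_NL^2(M)$ with
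\[
\AB{\eta_\lambda,x\eta_\lambda}~=~\tr(x),\qquad\norm{x\eta_\lambda-\eta_\lambda x}~\longrightarrow~0\qquad(x\in M).
\]
Let $M_1\supset M$ now denote the commutant of the right action of $N$ on $L^2(M)$. It acts on the left tensor factor, and this action commutes with the right action of $M$. Let $\Phi$ be a weak$^*$ cluster point of the states $\AB{\eta_\lambda,\bullet\,\eta_\lambda}$ of $M_1$. Then $\Phi$ extends $\tr$, and $\Phi(xy)=\Phi(yx)$ for $x\in M$ and $y\in M_1$. So the equation $\tr(E(y)x)=\Phi(yx)$ defines a conditional expectation $E\colon M_1\to M$.

Since $N$ is hyperfinite, $M_1$ is injective. Hence $M$ is injective. By Connes \cite{Con76}, an injective II$_1$ factor with separable predual is isomorphic to $\cR$.
\end{proof}

\begin{rem}
For $0<\ind(\alpha)<2$ the correspondence $\cI_\alpha$ is irreducible, since subfactors of index less than $4$ are. In Proposition \ref{contprop} it is a sum of two correspondences. We do not know which values above $2$ occur with irreducible $\cI_\alpha$. Nor have we examined how the non-normal part of the boundary representation behaves under cocycle perturbation.
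\end{rem}

\end{document}
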